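\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\eb}{\overline{e}}

\begin{document}

\title[The Kerner--N\'emethi conjecture in dimension three]{The geometric genus of a complete intersection singularity, and the Kerner--N\'emethi conjecture in dimension three}
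\author{Claude}
\date{Autonomous unpublished manuscript}

\footnotetext{Mathematics Classification Number: 32S25, 14B05, 13A35, 14F18}

\begin{abstract}
We prove the corrected Durfee conjecture of Kerner and N\'emethi in dimension three, in every codimension. For a three-dimensional isolated complete intersection singularity of codimension $r$, the Milnor number and the geometric genus satisfy $\mu>8(r+2)p_g/r$, and the constant is optimal for each $r$. The proof averages the colengths of the multiplier ideals of the maximal ideal over their weights, and estimates this average by differential operators in characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

The Milnor number was defined by Milnor for hypersurfaces, and its theory was carried over to complete intersections by Hamm, L\^e and Greuel (see \cite{Lo}). If $(X,0)\subset(\C^{n+r},0)$ is an isolated complete intersection singularity of dimension $n\geq 2$, its \textit{Milnor number} $\mu$ is the middle Betti number of a smoothing. Its \textit{geometric genus} $p_g$ is the length of $\omega_X/\pi_*\omega_Y$, where $\pi:Y\to X$ is a resolution.

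Durfee \cite{Du} conjectured that $6p_g\leq\mu$ when $n=2$, and the corresponding bound in dimension $n$ would be $(n+1)!\,p_g\leq \mu$. Kerner and N\'emethi showed that this fails for $r\geq 2$. They proposed the following correction \cite{KN1}, \cite{KN2}: for $n\geq 3$,
\begin{equation}\label{conj}
\mu\geq C_{n,r}\,p_g,\qquad C_{n,r}:=\binom{n+r-1}{n}\frac{(n+r)!}{S(n+r,r)\,r!},
\end{equation}
where $S(n+r,r)$ is the Stirling number of the second kind. They proved \eqref{conj} for homogeneous singularities \cite{KN2}, and for Newton nondegenerate ones whose diagrams are large multiples of fixed diagrams \cite{KN3}.

Most other work concerns surfaces or hypersurfaces. For surfaces we mention Xu--Yau \cite{XY}, Koll\'ar--N\'emethi \cite{KoN} and Enokizono \cite{En}. The case $r=1$ has recently been treated by reduction modulo $p$. Du proposed a proof, and Liu, Yau and Zhang proved a stronger inequality \cite{LYZ}; see \cite[\S 1.2]{LYZ} for Du's argument and the recent work on surfaces in $\C^3$. For $r\geq 2$, we know of no pair $(n,r)$ for which \eqref{conj} has appeared without a hypothesis on the equations.

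Here we settle the conjecture in its first dimension, $n=3$, where $C_{3,r}=8(r+2)/r$.

\begin{theorem}\label{main}
Suppose $(X,0)\subset (\C^{r+3},0)$ is a three-dimensional complete intersection with an isolated singular point. Then
$$
\frac{8(r+2)}{r}\,p_g\;\leq\;\mu-1 .
$$
\end{theorem}

The cases $n\geq 4$, $r\geq 2$ of \eqref{conj} are not treated in this paper.

The genus is the value at $t=0$ of the colength $h(t)$ of the multiplier ideal of $\fm^t$. These ideals are the sections of a parabolic line bundle on $Y$. As with the parabolic Chern character \cite{IS}, the average over the weights behaves better than the individual terms: a suitable average $\Phi(u)$ of $h$ is a cubic polynomial. In \S 3 we reduce the problem to a bound for this polynomial at a negative value of $u$.

In \S 4 we express $\Phi$ through the module generated by the derivatives of $(f_1\cdots f_r)^{p-1}$ in characteristic $p$, where the $f_i$ are the equations of $X$. For hypersurfaces, Frobenius coefficients and logarithmic operators on the first blow-up are the tools of Du and of \cite{LYZ}, and operators of order less than $p$ suffice. In codimension $r$ one needs orders up to $rp$. The symbols then lie in truncated symmetric powers, and the graded module acquires torsion of the same order of magnitude as $\Phi$.

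These two difficulties occupy \S\S 5--7. The truncated powers are compared with the full ones by convexity. The torsion cannot be computed, but on a hyperplane section we can bound its number of generators. This forces any torsion on the section to produce a definite amount of torsion on $X$, so that the unknown quantity drops out of the inequality. The numerical verification is in \S 8, and \S 9 shows by examples that the constant is optimal.

\section{Polar multiplicities and multiplier ideals}

Put $N=r+3$. By finite determinacy we may take the equations $f_1,\ldots,f_r$ to be polynomials in $x_1,\ldots,x_N$. Since $8(r+2)/r$ decreases with $r$, we may also assume that they have order at least $2$. Let $(O,\fm)$ be the local ring of affine $N$-space at the origin, $I=(f_1,\ldots,f_r)$ and $R=O/I$. Length is denoted by $\ell$.

Let $X_i$ be a general linear section of dimension $i$, with local ring $R_i$ and Milnor number $\mu_i$. We also write $X'=X_2$, and a prime on a module denotes its image under restriction to $X'$.

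\subsection{The Jacobian module}
Let $V_j=R[y_1,\ldots,y_r]_j$ be the module of forms of degree $j$. The \textit{Jacobian module} $M\subset V_1$ is generated by
$$
\xi_a=\sum_{i=1}^r\frac{\partial f_i}{\partial x_a}\,y_i,\qquad 1\leq a\leq N,
$$
and its powers $M^j\subset V_j$ have finite colength. Let $e_0=\mu_0+1$ be the multiplicity of $X$, and put
$$
e_i=\mu_i+\mu_{i-1}\quad (i=1,2,3),\qquad \eb_i=e_i\Big/\binom{i+r-1}{i}\quad (0\leq i\leq 3).
$$
Thus
\begin{equation}\label{mu}
\mu-1=e_3-e_2+e_1-e_0 .
\end{equation}
A general hyperplane is not a limit of tangent hyperplanes, so the derivatives in its directions generate a reduction of $M$. By the theorem of Buchsbaum--Rim and the formula of L\^e--Greuel, $e_i$ is therefore the Buchsbaum--Rim multiplicity of $MR_i$ (see \cite{Ga}). This means that
\begin{equation}\label{BR}
\ell\big(R_i[y]_j/M^jR_i\big)=\binom{j+r-1}{r-1}\Big(\eb_i\frac{j^i}{i!}+O(j^{i-1})\Big),\qquad i=1,2,3.
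\end{equation}

\subsection{Multiplier ideals}
Let $\pi:Y\to X$ be a log resolution of $\fm$ which is an isomorphism off the origin, with $\fm\cO_Y=\cO_Y(-Z)$. Let $\omega_0$ be the residue of $dx_1\wedge\cdots\wedge dx_N/(f_1\cdots f_r)$. For any real $t$ define an ideal $J(t)\subset R$ and its colength by
$$
J(t)\,\omega_0=\pi_*\omega_Y(-\lfloor tZ\rfloor),\qquad h(t)=\ell(R/J(t)).
$$
The function $h$ is nondecreasing and $h(0)=p_g$. If $x$ is a general linear form, the exceptional part of its divisor is $Z$, so
\begin{equation}\label{colon}
\fm J(t)\subset J(t+1),\qquad J(t+1):x=J(t).
\end{equation}
Let $h_2$ and $h_1$ be the same functions for $X_2$ and $X_1$.

\begin{lemma}\label{differences}
For $t\geq 0$ we have $h(t+1)-h(t)=h_2(t)$ and $h_2(t+1)-h_2(t)=h_1(t)$. If $m_1,m_2,\ldots$ are the multiplicities of the branches of $X_1$, then
$$
h_1(t)=\delta(X_1)+\sum_i\lfloor tm_i\rfloor .
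$$
In particular $h_1(t+1)-h_1(t)=e_0$ and $\int_0^1h_1(t)\,dt=e_1/2$.
\end{lemma}
\begin{proof}
The strict transform $Y_2$ of $X_2$ is smooth and transverse to the exceptional divisor. Adjunction gives
$$
0\to\omega_Y(-\lfloor tZ\rfloor)\stackrel{x}{\longrightarrow}\omega_Y(-\lfloor (t+1)Z\rfloor)\to\omega_{Y_2}(-\lfloor tZ|_{Y_2}\rfloor)\to 0 .
$$
By local vanishing \cite[\S 9.4]{La} this remains exact after $\pi_*$, which proves the first formula. The second is proved in the same way. The formula for $h_1$ is read off on the normalization. If $X_1$ has $b$ branches, the integral is $\delta+(e_0-b)/2$. This equals $e_1/2$ because $\mu_1=2\delta-b+1$ \cite{BG}.
\end{proof}

\subsection{Statement of the main estimate}
Let $\sigma_m$ be the sum of $m$ independent variables uniformly distributed on $[0,1]$, let $\rho_m$ be its density, and write $\EE$ for expectation. Put $s_+=\max(s,0)$ and
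\begin{gather*}
24a_3=\frac{3r}{r+2}\,e_3-\frac{4r+2}{r+1}\,e_2+2e_1,\qquad 24a_2=\frac{6r+2}{r+1}\,e_2-4e_1,\\
e_*=e_2-\frac{r+1}{2}\,e_1 .
\end{gather*}
Fix real numbers $0\leq c\leq\theta\leq\frac12$, and set $\eta=\frac12-\theta$ and $\kappa=\frac{r+1}{2}+\theta$. The error term will be
$$
\cE=\frac{(\theta-c)\,r}{6(r+1)}\,e_*+\frac{c^2}{4}\,e_1+\frac{e_1}{2r}\,\EE\Big[(r-\sigma_r)\big(\tfrac r2-\eta-\sigma_r\big)_+^2\Big].
$$

\begin{theorem}\label{estimate}
We have $e_*\geq 0$, $e_1\geq re_0$, and
$$
p_g\leq a_3+\eta a_2+\frac{\theta^2}{4}\,e_1+\cE .
$$
\end{theorem}

The first two inequalities are contained in Lemma \ref{RR}. Theorem \ref{main} will follow by choosing $\theta$ and $c$ according to $r$.

\section{Reduction to an averaged inequality}

Introduce the forms
$$
q_3(s,l)=\tfrac16\big(\eb_3s^3+3\eb_2s^2l+3\eb_1sl^2+\eb_0l^3\big),\qquad q_2=\partial q_3/\partial l,
$$
and for $u\geq 0$ put
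$$
\Phi(u)=\EE\,h(u+\sigma_N),\qquad \Psi(u)=\EE\,q_3(\sigma_r,u+\sigma_r).
$$

\begin{lemma}\label{affine}
The functions $\Phi$ and $\Psi$ are polynomials, and $\Psi-\Phi$ has degree at most one. Furthermore
$$
(\Psi-\Phi)(-\kappa)\leq a_3+\eta a_2+\frac{\theta^2}{4}e_1-p_g .
$$
\end{lemma}
\begin{proof}
For $0\leq\alpha<1$ and integers $n\geq 0$, Lemma \ref{differences} gives $h(\alpha+n)=P_\alpha(n)$, where
$$
P_\alpha(s)=h(\alpha)+s\,h_2(\alpha)+\binom s2h_1(\alpha)+\binom s3e_0 .
$$
The Fourier transform of $\rho_N$ vanishes to order $N\geq 4$ at the nonzero integers. By Poisson summation, $\sum_{n\in\Z}P(t+n)\rho_N(t+n)=\EE P(\sigma_N)$ for any cubic $P$ and any $t$. Hence
$$
\Phi(u)=\int_0^1\EE\,P_\alpha(u+\sigma_N-\alpha)\,d\alpha ,
$$
which is a polynomial.

Write $u=\eta-(r+2)/2$, treating $\eta$ for the moment as a free variable. Recall that $\sigma_m$ is symmetric about $m/2$, with variance $m/12$. Using $\int_0^1h_1=e_1/2$ we find
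$$
\Phi(u)=\int_0^1\Big(h(\alpha)+(\eta+\tfrac12-\alpha)h_2(\alpha)+w(\alpha)h_1(\alpha)\Big)d\alpha+\Gamma,
$$
where $w(\alpha)=\frac12(\alpha^2-\frac13)-\eta(\alpha-\frac12)$ and
$$
\Gamma=\frac{e_1}{4}\Big(\eta^2-\eta+\frac{N+1}{12}\Big)+\frac{e_0}{6}\Big((\eta-1)^3+\frac{r(\eta-1)}{4}\Big).
$$
On the other hand, with $s=\sigma_r$ and $l=u+\sigma_r$,
\begin{align*}
\EE s^3&=\tfrac18r^2(r+1), & \EE s^2l&=\tfrac1{12}\big(r^2+(\eta-1)r(3r+1)\big),\\
\EE l^3&=(\eta-1)^3+\tfrac r4(\eta-1), & \EE sl^2&=r\big(\tfrac12(\eta-1)^2+\tfrac16(\eta-1)+\tfrac r{24}\big).
\end{align*}
These give $\Psi(u)=a_3+\eta a_2+\Gamma$. So $\Psi-\Phi$ has degree at most one.

Now take $\eta=\frac12-\theta$, so that $u=-\kappa$. We bound the three terms of the integral from below. The first is at least $h(0)=p_g$. The weight $\eta+\frac12-\alpha$ has integral $\eta\geq 0$, and its negative part has integral $\theta^2/2$. Since $h_2$ is nonnegative and nondecreasing, the second term is at least
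$$
-\frac{\theta^2}{2}\big(h_2(1)-h_2(0)\big)=-\frac{\theta^2}{2}h_1(0)\geq-\frac{\theta^2}{4}e_1 .
$$
Finally $\int_\beta^1w=\frac16\beta(1-\beta)(1+\beta-3\eta)$. This vanishes for $\beta=0$, and its values at $\beta$ and $1-\beta$ add up to $\theta\beta(1-\beta)\geq 0$. The jumps of $h_1$ in $(0,1)$ are symmetric under $\beta\mapsto 1-\beta$, so the third term is nonnegative.
\end{proof}

Let a dot denote the derivative in $u$. A polynomial of degree at most one is determined by its value and derivative at $0$. So the bound for $p_g$ in Theorem \ref{estimate} is reduced to the following statement, which is proved in \S 7.

\begin{proposition}\label{averaged}
$\Phi(0)-\kappa\dot\Phi(0)\leq\Psi(0)-\kappa\dot\Psi(0)+\cE$.
\end{proposition}

\section{The average in characteristic $p$}

\subsection{Conventions}\label{conventions}
Choose a finitely generated ring $\Lambda\subset\C$ over which the $f_i$ and $Y$ are defined. Choose $\lambda_1,\ldots,\lambda_N\in\C$ algebraically independent over $\Lambda$. From now on $X'$ is cut out by $x=\sum\lambda_ax_a$, and $X_1$ is cut out in $X'$ by a general linear form $z$ with integer coefficients.

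Any finite collection of the objects below is defined over a finitely generated ring $\Lambda_1\supset\Lambda[\lambda]$. The image of ${\rm Spec}\,\Lambda_1$ contains a dense open subset of ${\rm Spec}\,\Lambda[\lambda]$. So for arbitrarily large $p$ there is a map from $\Lambda_1$ to an algebraically closed field $k$ of characteristic $p$, which takes $\Lambda$ onto a finite field $k_0$ and keeps the $\lambda_a$ algebraically independent over $k_0$. We use the same letters for the reductions to $k$.

We use generic freeness in the form \cite[Lemma 8.1]{HR}. It applies to a finitely generated module over a finitely generated algebra, and to its quotient by a finitely generated module over a finitely generated subalgebra. Thus one localization of $\Lambda_1$ makes a graded module of this kind commute with reduction in all degrees at once. Only countably many such conditions occur. Fix a sequence of reductions, with $p\to\infty$, along which each of them eventually holds. The symbols $O(\cdot)$ and $o(\cdot)$ refer to this sequence and are uniform in the other indices. The index $j$ runs over $0\leq j\leq N(p-1)$.

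\subsection{Derivatives of the equations}
Work over $k$. The derivations $\partial_a=\partial/\partial x_a$ act on $A=O/(f_1^p,\ldots,f_r^p)$. Put $g=(f_1\cdots f_r)^{p-1}$, and for $v\geq 0$ put
$$
E_v=\sum_{\beta\in\N^N}\fm^{v+|\beta|}\,\partial^\beta g\;\subset\;A .
$$

\begin{lemma}\label{frobenius}
For fixed $v$,
\begin{align*}
\ell(A/E_v)&\geq\Phi(0)\,p^N-o(p^N),\\
\ell\big(A/(E_v+xA)\big)&\leq\dot\Phi(0)\,p^{N-1}+o(p^{N-1}).
\end{align*}
\end{lemma}
\begin{proof}
Let $\bC:O\to O$ be the Cartier operator, defined by
\begin{equation}\label{cartier}
\bC(\phi)^p=(-1)^N\partial_1^{p-1}\cdots\partial_N^{p-1}\phi .
\end{equation}
It kills derivatives and induces a map $A\to R$. Write $\mathbf x^b$ for monomials in $x_1,\ldots,x_N$, let $b$ run over $\{0,\ldots,p-1\}^N$, and put $b^*=(p-1,\ldots,p-1)-b$. Then
$$
\phi=\sum_b\mathbf x^{b^*}\,\bC(\mathbf x^b\phi)^p,
$$
and the coefficients $\bC(\mathbf x^b\phi)$ give a semilinear bijection $A\to\bigoplus_bR$.

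The map $\Tr(\phi)=\bC(g\phi)$ on $R$ is the Cartier operator of $X$ in the frame $\omega_0$. Applying the Cartier operator of $Y$, and using $\lfloor ptZ\rfloor\geq p\lfloor tZ\rfloor$, we get $\Tr\,J(pt)\subset J(t)$.

For $w\in\Z$ define a submodule of $A$ by
$$
H_w=\Big\{\phi\;:\;\bC(\fm^s\phi)\subset J\Big(\frac{w+s}{p}\Big)\text{ for all }s\geq 0\Big\}.
$$
By \eqref{colon} it suffices to test the condition on the monomials $\mathbf x^b$. Hence
$$
n(w):=\ell(A/H_w)=\sum_bh\Big(\frac{w+|b|}{p}\Big),
$$
and $n(w)/p^N\to\Phi(u)$ whenever $w/p\to u\geq 0$.

Choose $c_0$ with $1\in J(-c_0)$, so that $\fm^s\subset J(s-c_0)$. Integration by parts gives $\bC(\fm^sE_v)\subset\Tr(\fm^{v+s})$. Therefore $E_v\subset H_{v-c_0}$, and the first inequality follows.

For the second, fix a rational $\epsilon>0$ and put $w=\lceil\epsilon p\rceil$. We claim that $H_w\subset E_v$ for large $p$. For fixed rational $t>0$ and large $p$, the ideal $J(t)$ is the test ideal $\tau(\fm^t)$ \cite[Theorem 6.8]{HY}. By \cite[Lemma 2.1]{HT},
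$$
\tau(\fm^t)=\sum_{e\geq 0}\Tr^e\big(d\,\fm^{\lceil tp^e\rceil}\big)
$$
for a suitable test element $d$, which can be taken in any power of $\fm$. Since $\fm^{sq}\subset(\fm^{s-N})^{[q]}$ for $q$ a power of $p$, we get $J(t)\subset\Tr(\fm^{\lfloor tp\rfloor-N})$. Apply this to the finitely many positive multiples $t$ of $\epsilon/2$ below $N+\epsilon$. For large $p$ and all $b$ it gives
$$
J\Big(\frac{w+|b|}{p}\Big)\subset\Tr(\fm^{v+|b|}).
$$
If $\phi\in\fm^{v+|b|}$, then $\mathbf x^{b^*}\Tr(\phi)^p\in E_v$ by \eqref{cartier} and the Leibniz rule. This proves the claim.

Next, $H_i:x=H_{i-1}$ for all $i$. One inclusion is clear. The other follows from $x\,\bC(\psi\phi)=\bC(x^{p-1}\psi\cdot x\phi)$ and \eqref{colon}. Consequently $\ell(A/(H_i+xA))=n(i)-n(i-1)$, and this is nondecreasing in $i$. So
$$
\ell\big(A/(E_v+xA)\big)\leq\frac{n(2w)-n(w)}{w}=\Big(\frac{\Phi(2\epsilon)-\Phi(\epsilon)}{\epsilon}+o(1)\Big)p^{N-1}.
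$$
Now let $\epsilon\to 0$.
\end{proof}

\subsection{Symbols}
Let $U_j\subset V_j$ be the free summand spanned by the monomials divisible by some $y_i^p$. Put $S_j=\fm^{v+j}M^j$.

\begin{lemma}\label{symbols}
There is a $v\geq 1$, independent of $p$, with the following property. There are submodules $C_j\subset S_j\cap U_j$, defined over $k_0$ and of finite colength in $U_j$, which contain $\sum_a\xi_a^p\,\fm^{v+j}M^{j-p}$ when $j\geq p$ and satisfy
\begin{align*}
\ell(A/E_v)&\leq\sum_j\big(\ell(V_j/S_j)-\ell(U_j/C_j)\big),\\
\ell\big(A/(E_v+xA)\big)&\geq\sum_j\big(\ell(V'_j/S'_j)-\ell(U'_j/C'_j)\big)-O(p^{N-2}).
\end{align*}
\end{lemma}
\begin{proof}
We start in characteristic zero. Let $\delta_X$ be the class of $1/(f_1\cdots f_r)$ in the local cohomology module $H^r_I(O)$. For $v,j\geq 0$ put
$$
\widehat F_{v,j}=\sum_{|\beta|\leq j}\fm^{v+|\beta|}\partial^\beta\delta_X,\qquad \widehat S_{v,j}=\widehat F_{v,j}/\widehat F_{v,j-1}.
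$$
Then $\widehat S$ is a cyclic module over the standard bigraded ring of symbols $\bigoplus_{v,j}\fm^{v+j}O[\partial_1,\ldots,\partial_N]_j$. Taking the leading pole along $X$ gives surjections $\widehat S_{v,j}\to\fm^{v+j}M^j$, under which $\partial_a$ acts as $\xi_a$. They are isomorphisms off the origin.

Let $B$ be the blow-up of the origin in affine $N$-space, with exceptional divisor $B_0$. On the chart where $x_1$ generates $\fm$, the vector fields $x_1\partial_a$ are a basis of $T_B(-\log B_0)$. So the biprojective spectrum of the ring of symbols is $B\times\PP^{N-1}$, the projectivized logarithmic cotangent bundle. The support of the sheaf associated to $\widehat S$ is the projectivized characteristic variety of $\cD_B(\log B_0)\delta_X$.

We use the following theorem of Ginsburg \cite[Appendix]{Gi}, see also \cite{WZ}. Suppose a coherent logarithmic $\cD$-module has no torsion along the boundary and is regular holonomic on its complement. Then its characteristic variety is the closure of the part lying over the complement. In our case the support of $\widehat S$ is therefore irreducible of dimension $N-1$, and its part over $B_0$ has dimension at most $N-2$.

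Consider the finitely generated bigraded module with components
$$
L_{v,j}=\ker\big(\widehat S_{v,j}/x\widehat S_{v-1,j}\to\fm^{v+j}M'^j\big).
$$
It is supported over $B_0$ and on the general hyperplane $x=0$, hence in dimension at most $N-3$. Its Hilbert function is polynomial when both indices are large. So we can fix $v\geq 1$ such that $\ell(L_{v,j})=O(j^{N-3})$. By \S\ref{conventions} this bound persists in the reductions, which we now consider.

For a map with kernel and cokernel of finite length, call $\ell({\rm coker})-\ell(\ker)$ its \textit{index}. The index is additive in finite filtrations. Filter $E_v$ by the order $|\beta|$, with graded pieces $G_{v,j}$. Filter $A$ by the ideals $I^{r(p-1)-j}A$, where negative powers are the unit ideal. The graded pieces of $A$ are identified with $V_j/U_j$ by
$$
y^a\longmapsto\prod_i(-1)^{a_i}a_i!\,f_i^{p-1-a_i},
$$
and the derivations again act as the $\xi$'s. Off the origin the maps $G_{v,j}\to V_j/U_j$ are all surjective. There the two filtrations agree, so these maps are isomorphisms.

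Division by $(f_1\cdots f_r)^p$ embeds $A$ in $H^r_I(O)$, commutes with derivations, and takes $g$ to $\delta_X$. So the reduction of $\widehat S_{v,j}$ surjects onto $G_{v,j}$, compatibly with the maps to $V_j/U_j$. Let $C_j$ be the image in $S_j$ of the kernel of this surjection. It lies in $U_j$ and equals $U_j$ off the origin. It contains the stated submodule because $\partial_a^p=0$.

The module $S_j/C_j$ is a quotient of $G_{v,j}$. So the index of $G_{v,j}\to V_j/U_j$ is at most that of $S_j/C_j\to V_j/U_j$, which is $\ell(V_j/S_j)-\ell(U_j/C_j)$. Summing over $j$ gives the first inequality.

The left side of the second inequality is at least the index of $E_v/xE_{v-1}\to A/xA$. The graded pieces of the source are quotients of $G_{v,j}/xG_{v-1,j}$, and those of the target are $V'_j/U'_j$. So this index is at least the sum of the indices of the maps $G_{v,j}/xG_{v-1,j}\to V'_j/U'_j$. Each of these factors through a surjection onto $S'_j/C'_j$, whose kernel is a quotient of $L_{v,j}$. This gives the second inequality.
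\end{proof}

\section{The hyperplane section}

Choose a resolution $Y'\to X'$ on which $\fm$ is invertible, and write again $\fm\cO_{Y'}=\cO(-Z)$. We also require, for each $i$, that the $i\times i$ minors of the last $i$ rows of the Jacobian matrix generate an invertible ideal. Then the subsheaf $\cM\subset\bigoplus\cO y_i$ generated by the $\xi_a$ is locally free. The coordinate flag induces a filtration of $\cM$ with quotients $\cO(-D_1),\ldots,\cO(-D_r)$, where the $D_i$ are effective exceptional divisors. Put $D=\sum D_i$. Write $\langle\,,\rangle$ for minus the intersection form on exceptional divisors, and $\|\cdot\|$ for its norm.

The modules
\begin{equation}\label{small}
H^0\big(\Sym^j\cM(-lZ)\big)\big/\fm^lM'^j\quad\text{and}\quad H^1\big(\Sym^j\cM(-lZ)\big)
\end{equation}
have length $O((j+l+1)^r)$. Indeed, summed over $j,l\geq 0$ they are finitely generated over the Rees algebra $\bigoplus\fm^lM'^j$ and are killed by a power of $\fm$. The biprojective spectrum of this algebra is integral of dimension $r+1$, so their supports have dimension at most $r$. The same reasoning applies when one of the indices is fixed. By \S\ref{conventions} the bound is uniform in $p$.

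In characteristic $p$, let $\cU_j=\sum_a\xi_a^p\,\Sym^{j-p}\cM$, which is zero for $j<p$, and let $\cT_j=\Sym^j\cM/\cU_j$. In a local frame of $\cM$, the sheaf $\cT_j$ is free on the monomials with all exponents less than $p$. Let $t_j$ be its rank, and let $t_j^+$ be the number of such monomials of degree $j$ in $r+1$ variables. The bundle $\cT_j$ embeds in the trivial bundle associated to $V'_j/U'_j$. It has a filtration with quotients $\cO(-\sum a_iD_i)$, for $a\in\{0,\ldots,p-1\}^r$ with $|a|=j$.

\subsection{Truncated symmetric powers}

\begin{lemma}\label{RR}
Put $\Delta=\frac{2r}{r+1}e_2-\|D\|^2$. Then $0\leq\Delta\leq\frac{2r}{r+1}e_*$ and $e_1\geq re_0$. There are numbers $\varepsilon_j$ such that, for $0\leq l\leq v+j$,
$$
\ell\big(V'_j/(\fm^lM'^j+U'_j)\big)=t_j\,q_2(j,l)-\varepsilon_j+O(p^r),
$$
and
$$
\sum_j\varepsilon_j=\frac{\Delta}{12}\,p^{N-1}+o(p^{N-1}),\qquad
\sum_jj\,\varepsilon_j=\frac{r+1}{2}\cdot\frac{\Delta}{12}\,p^{N}+o(p^{N}).
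$$
\end{lemma}
\begin{proof}
There is no $H^2$ on $Y'$. So by \eqref{small}, both $H^1(\cU_j(-lZ))$ and $H^1(\cT_j(-lZ))$ have length $O(p^r)$. The image of $\fm^lM'^j$ therefore has colength $O(p^r)$ in $H^0(\cT_j(-lZ))$. For an effective exceptional divisor $G$ we have $\chi(\cO_G)=\frac12(\|G\|^2-K_{Y'}\cdot G)$. It follows that the length in the statement is
$$
\frac12\sum_a\Big\|\sum_ia_iD_i+lZ\Big\|^2+O(p^r),
$$
summed over the exponents $a$ occurring in $\cT_j$.

The same computation for $\Sym^j\cM$, compared with \eqref{BR}, gives
$$
2e_2=\|D\|^2+\sum_i\|D_i\|^2 .
$$
Restriction to $X_1$ gives $e_1=\langle D,Z\rangle$ and $e_0=\|Z\|^2$. Since $\sum\|D_i\|^2\geq\|D\|^2/r$, we have $\Delta\geq 0$. The divisor $D-rZ$ is effective because the $f_i$ have order at least $2$, and both $-D$ and $-Z$ are nef. Hence $e_1\geq re_0$ and $\|D\|^2\geq re_1$. The latter is the upper bound for $\Delta$.

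By symmetry of the set of exponents, the formula for the length holds with
$$
\varepsilon_j=\frac12\sum_a\Big(\eb_2j^2-\Big\|\sum_ia_iD_i\Big\|^2\Big).
$$
For $u$ uniformly distributed on $[0,1]^r$ we have
\begin{align*}
\EE\Big\|\sum u_iD_i\Big\|^2&=\frac{\|D\|^2+e_2}{6}, & \eb_2\,\EE|u|^2&=\frac{(3r+1)e_2}{6(r+1)},\\
\EE\Big(|u|\,\Big\|\sum u_iD_i\Big\|^2\Big)&=\frac{(r+1)\|D\|^2+re_2}{12}, & \eb_2\,\EE|u|^3&=\frac{re_2}{4},
\end{align*}
where $|u|=\sum u_i$. The two differences are $\Delta/6$ and $(r+1)\Delta/12$. Passing to Riemann sums gives the last assertions.
\end{proof}

\subsection{Generators of the torsion}
Put $\Omega_j=M'^j\cap U'_j$.

\begin{lemma}\label{torsion}
There are numbers $\gamma_j\geq 0$ such that, for all integers $s\geq 0$,
$$
\ell\Big(\frac{S'_j\cap U'_j}{C'_j+z^{v+j+s}\Omega_j}\Big)\leq s\gamma_j+O(p^r),
\qquad
\gamma_j\leq e_1\Big(t_j^+-\frac jr\,t_j\Big)+O(p^{r-1}).
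$$
\end{lemma}
\begin{proof}
For $j<p$ take $\gamma_j=0$. For $j\geq p$ define a vector bundle $\cK$ by
$$
0\to\cK\to(\Sym^{j-p}\cM)^{\oplus N}\xrightarrow{(\xi_a^p)}\cU_j\to 0,
$$
and put $\gamma_j=h^1(\cK|_Z)$ and $L=v+j$. For $l=0$ and $l=L$ consider the connecting map
$$
K_l:=\frac{\fm^lM'^j\cap U'_j}{\sum_a\xi_a^p\,\fm^lM'^{j-p}}\longrightarrow H^1(\cK(-lZ)).
$$
By \eqref{small}, its kernel and cokernel have length $O(p^r)$. The module in the statement is a quotient of $K_L/z^{L+s}K_0$. So it suffices to bound the cokernel of $z^{L+s}:H^1(\cK)\to H^1(\cK(-LZ))$.

The divisor of $z$ is the sum of $Z$ and an affine curve. Hence $z^L:H^1(\cK)\to H^1(\cK(-LZ))$ is surjective, and $H^1(\cK)/zH^1(\cK)=H^1(\cK|_Z)$. The cokernel of $z^{L+s}$ is a quotient of $H^1(\cK)/z^sH^1(\cK)$, which has length at most $s\gamma_j$.

It remains to bound $\gamma_j$. Put $Q_j=H^0(Z,\Sym^j\cM)$ and $Q=\bigoplus Q_j$. The tautological bundle on the $r$-dimensional projective scheme $\PP(\cM|_Z)$ is generated by the $\xi_a$. So $h^1(Z,\Sym^j\cM)=O(j^{r-1})$, and $Q$ is a finite $k[\xi]$-module with $\dim Q_j=e_1j^r/r!+O(j^{r-1})$. Restricting to $Z$ the sequences which define $\cK$ and $\cT_j$ gives
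$$
\gamma_j\leq\dim\Big(Q\big/\sum_a\xi_a^pQ\Big)_j-h^0(\cT_j|_Z)+O(p^{r-1}).
$$
Here $h^0(\cT_j|_Z)\geq\chi(\cT_j|_Z)=t_j\big(je_1/r+\chi(\cO_Z)\big)$.

Choose, in characteristic zero, general linear combinations $\zeta_0,\ldots,\zeta_r$ of the $\xi_a$. Over the polynomial ring in these, $Q$ is finite of rank $e_1$. It contains a graded free submodule of that rank, whose quotient has Hilbert function $O(j^{r-1})$. In characteristic $p$ the $\zeta_i^p$ are combinations of the $\xi_a^p$. So the first term on the right is at most $e_1t_j^++O(p^{r-1})$.
\end{proof}

\section{Comparison of the cube with the simplex}

\subsection{Slices}
For a submodule $P\subset V_j$ and $i\geq 0$, let $P(i)$ be the image in $V'_j$ of $P:x^i$. Thus $P(0)=P'$. If $P$ has finite colength, filtering by powers of $x$ gives
\begin{equation}\label{slices}
\ell(V_j/P)=\sum_{i\geq 0}\ell(V'_j/P(i)).
\end{equation}
The same holds with $U_j$ in place of $V_j$.

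The next lemma is the argument of differentiating a generic linear form, familiar from the work of Strano and Green (see \cite{Gr}). We need it in all characteristics.

\begin{lemma}\label{green}
Suppose $P$ is defined over a field over which the $\lambda_a$ are algebraically independent. Then $z^iP(i)\subset P(0)$.
\end{lemma}
\begin{proof}
The kernel of $x^i$ on $V_j/P$ is generated by elements $\phi(\lambda)$ which are polynomial in $\lambda$. In the identity $x^i\phi(\lambda)=0$, translate $\lambda$ by $t$ times the coefficient vector of $z$. This replaces $x$ by $x+tz$. The coefficient of $t^i$ in the resulting identity shows that $z^i\phi(\lambda)$ is a multiple of $x$ in $V_j/P$.
\end{proof}

\subsection{Convexity}
The following is a continuous counterpart of the FKG inequality used by Kerner and N\'emethi for Newton diagrams \cite{KN3}, \cite{KN4}.

\begin{lemma}\label{FKG}
Suppose $0<s<r$, and $\psi$ is a bounded convex function on the interior of the simplex $\Sigma=\{a_i\geq 0,\ \sum a_i=s\}$. Then the mean of $\psi$ on $\Sigma\cap[0,1]^r$ is at most its mean on $\Sigma$.
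\end{lemma}
\begin{proof}
We may symmetrize $\psi$ and work in the chamber $a_1\geq\cdots\geq a_r$. Its vertices are $\mathbf v_i=(s/i,\ldots,s/i,0,\ldots,0)$. A uniform point of the chamber is $a=\sum(w_i-w_{i-1})\mathbf v_i$, where $w_0=0$, $w_r=1$, and $w_1\leq\cdots\leq w_{r-1}$ are the order statistics of $r-1$ independent uniform variables.

Increasing $w_i$ moves $a$ in the direction $\mathbf v_i-\mathbf v_{i+1}$, which decreases no partial sum $a_1+\cdots+a_m$. The old point is then in the convex hull of the permutations of the new one, so $\psi$ does not decrease. Thus $\psi$ is a nondecreasing function of the independent variables, while the indicator of $\{a_1\leq 1\}$ is nonincreasing. By Harris's inequality \cite{Ha} their covariance is at most zero.
\end{proof}

\begin{proposition}\label{tail}
Put $m=\lfloor cp\rfloor$. In characteristic $p$,
$$
\sum_j\sum_{i\geq m}\ell\Big(\frac{V'_j}{M^j(i)+U'_j}\Big)\leq
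\sum_jt_j\Big(\frac{\eb_3j^3}{6}-\frac{m\eb_2j^2}{2}+\frac{m^2\eb_1j}{2}\Big)+o(p^N).
$$
\end{proposition}
\begin{proof}
Order the monomials in $y$ lexicographically. For $w=(a,i)\in\N^{r+1}$ let $\fa(w)\subset R_2$ be the ideal of coefficients of $y^a$ in those elements of $M^{|a|}(i)$ which involve no larger monomial. Write $b(w)$ for its colength in characteristic zero, and $b_p(w)$ for its colength in characteristic $p$.

In either case $\fa(w)\fa(w_1)\subset\fa(w+w_1)$. Choose $K$ with $\fm^KV_1\subset M$. Then $\fa(w)\supset\fm^{K|a|}$, and $\fa(w)=R_2$ for $i\geq K|a|$. An ideal $\fa\supset\fm^n$ of $R_2$ needs at most $\ell(R_2/(\fa,z))+e_0\leq e_0(n+1)$ generators. It follows that
\begin{equation}\label{lipschitz}
b(w+w_1)\leq b(w)+O\big(|w_1|(|w|+|w_1|)\big),
\end{equation}
and the same holds for $b_p$, uniformly in $p$.

For rational $w$, the theorem that volume equals multiplicity for graded families of ideals (\cite[Theorem 3.8]{LM}, \cite{Cu}) says that the limits
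$$
\varphi(w):=\lim_n\frac{b(nw)}{n^2}=\lim_n\frac{e(\fa(nw))}{2n^2}
$$
exist and agree. Here $e$ is the Samuel multiplicity. Teissier's inequality $e(\fa\mathfrak b)^{1/2}\leq e(\fa)^{1/2}+e(\mathfrak b)^{1/2}$ (see \cite[\S 1.6]{La}) shows that $\sqrt\varphi$ is subadditive. So $\varphi$ extends to a continuous convex function on the open orthant, homogeneous of degree $2$.

Suppose $w/p$ stays in a compact subset of the open orthant. Comparing with nearby rational points on both sides by \eqref{lipschitz}, we get $b(w)=\varphi(w)+o(p^2)$ uniformly. We also have
$$
b_p(w)\leq\varphi(w)+o(p^2).
$$
Indeed, fix $n$ and a rational point $w_0$ with $nw_0$ integral. For large $p$, the reduction of $\fa(nw_0)$ is contained in the corresponding ideal of characteristic $p$, and its powers have the same colengths as in characteristic zero. Take finitely many points $w_0$ forming a fine grid, take $n$ large, and apply \eqref{lipschitz}. Since $b$ and $b_p$ are $O(p^2)$, the points near the boundary of the orthant are negligible in the sums below.

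An element of $V'_j/U'_j$ can be reduced by elements of $M^j(i)$ whose leading exponents lie in the cube $\{0,\ldots,p-1\}^r$. Therefore the left side of the proposition is at most the sum of $b_p(a,i)$ over $a$ in the cube and $i\geq m$. On the other hand, in characteristic zero $\ell(V'_j/M^j(i))=\sum_{|a|=j}b(a,i)$. Apply Lemma \ref{FKG} to $\varphi$ on each slice where $|a|$ and $i$ are fixed. It shows that the left side is at most
$$
\sum_jt_j\binom{j+r-1}{r-1}^{-1}\sum_{i\geq m}\ell\big(V'_j/M^j(i)\big)+o(p^N),
$$
where the lengths are now taken in characteristic zero.

By Lemma \ref{green}, $M^j(i)/M'^j$ lies in the kernel of $z^i$ on $V'_j/M'^j$. That kernel has length at most $i\,\ell(R_1[y]_j/M^jR_1)$. Together with \eqref{slices} this gives
$$
\sum_{i\geq m}\ell\big(V'_j/M^j(i)\big)\leq\ell(V_j/M^j)-m\,\ell(V'_j/M'^j)+\frac{m^2}{2}\,\ell\big(R_1[y]_j/M^jR_1\big).
$$
Now use \eqref{BR}.
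\end{proof}

\section{Proof of the averaged inequality}

We put together the three previous sections to prove Proposition \ref{averaged}. Define
$$
\alpha_j(i)=\ell\Big(\frac{V'_j}{S_j(i)+U'_j}\Big),\qquad
\beta_j(i)=\ell\Big(\frac{S_j(i)\cap U'_j}{C_j(i)}\Big).
$$
Their difference is $\ell(V'_j/S_j(i))-\ell(U'_j/C_j(i))$. By \eqref{slices} and Lemmas \ref{frobenius} and \ref{symbols},
\begin{align}
\Phi(0)\,p^N&\leq\sum_{j}\sum_{i\geq 0}\big(\alpha_j(i)-\beta_j(i)\big)+o(p^N),\label{total}\\
\dot\Phi(0)\,p^{N-1}&\geq\sum_j\big(\alpha_j(0)-\beta_j(0)\big)-o(p^{N-1}).\label{first}
\end{align}

\subsection{The cokernels}
Put $L=v+j$. We have
\begin{equation}\label{inclusions}
S_j(i)\supset\fm^{L-i}M'^j\quad(i\leq L),\qquad S_j(L+i)\supset M^j(i)\supset M'^j\quad(i\geq 0).
\end{equation}
So Lemma \ref{RR} gives
$$
\sum_{i<L+m}\alpha_j(i)\leq t_j\sum_{l=1}^Lq_2(j,l)+m\,t_jq_2(j,0)-(L+m)\varepsilon_j+O(p^{r+1}).
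$$
Proposition \ref{tail} bounds the remaining terms. When we add the two bounds, the terms $m\,t_j\eb_2j^2/2$ cancel. Also $\eb_3j^3/6+\int_0^jq_2(j,l)\,dl=q_3(j,j)$, and $\eb_1\EE\sigma_r=e_1/2$. Hence
\begin{equation}\label{alpha}
\sum_{j,i}\alpha_j(i)\leq\Big(\Psi(0)+\frac{c^2e_1}{4}-\frac{\Delta}{12}\Big(\frac{r+1}{2}+c\Big)+o(1)\Big)p^N .
\end{equation}

\subsection{The kernels}
Lemma \ref{RR} also gives
$$
\sum_j\alpha_j(0)=\Big(\dot\Psi(0)-\frac{\Delta}{12}+o(1)\Big)p^{N-1}.
$$
By \eqref{first}, the torsion on the hyperplane section satisfies
\begin{equation}\label{betazero}
\sum_j\beta_j(0)\geq\Big(\dot\Psi(0)-\dot\Phi(0)-\frac{\Delta}{12}-o(1)\Big)p^{N-1}.
\end{equation}

We now show that this torsion persists in the later slices. Since $C_j$ is defined over $k_0$, Lemma \ref{green} shows that multiplication by $z^i$ induces a map
$$
(S_j(i)\cap U'_j)/C_j(i)\longrightarrow U'_j/C'_j .
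$$
By \eqref{inclusions} its image contains the image of $z^{\max(i,L)}\Omega_j$. Lemma \ref{torsion} therefore gives
$$
\beta_j(i)\geq\beta_j(0)-(i-L)_+\gamma_j-O(p^r).
$$
Use this for $i<n:=\lfloor\kappa p\rfloor$, and use $\beta_j(i)\geq 0$ for $i\geq n$. Then
\begin{equation}\label{beta}
\sum_{j,i}\beta_j(i)\geq n\sum_j\beta_j(0)-\frac12\sum_j\gamma_j(n-j)_+^2-O(p^{N-1}).
\end{equation}
The densities satisfy the spline recurrence
$$
r\rho_{r+1}(s)=s\rho_r(s)+(r+1-s)\rho_r(s-1).
$$
As $\kappa-1=\frac r2-\eta$, the bound for $\gamma_j$ yields
\begin{align*}
\frac{1}{2p^N}\sum_j\gamma_j(n-j)_+^2
&\leq\frac{e_1}{2}\int\Big(\rho_{r+1}(s)-\frac sr\rho_r(s)\Big)(\kappa-s)_+^2\,ds+o(1)\\
&=\frac{e_1}{2r}\,\EE\Big[(r-\sigma_r)\big(\tfrac r2-\eta-\sigma_r\big)_+^2\Big]+o(1).
\end{align*}

\subsection{Conclusion}
Substitute \eqref{alpha}, \eqref{betazero} and \eqref{beta} in \eqref{total}, divide by $p^N$, and let $p\to\infty$. The coefficient of $\Delta/12$ is $\kappa-\frac{r+1}{2}-c=\theta-c$. We get
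\begin{multline*}
\Phi(0)-\kappa\dot\Phi(0)\leq\Psi(0)-\kappa\dot\Psi(0)+(\theta-c)\frac{\Delta}{12}+\frac{c^2e_1}{4}\\
+\frac{e_1}{2r}\,\EE\Big[(r-\sigma_r)\big(\tfrac r2-\eta-\sigma_r\big)_+^2\Big].
\end{multline*}
Since $\theta\geq c$ and $\Delta\leq\frac{2r}{r+1}e_*$, this proves Proposition \ref{averaged}. With Lemma \ref{affine}, the proof of Theorem \ref{estimate} is complete. \qed

\section{The Kerner--N\'emethi inequality}

\begin{proof}[Proof of Theorem \ref{main}]
We have to show that $24p_g\leq\frac{3r}{r+2}(\mu-1)$. From \eqref{mu}, the definition of $e_*$, and $e_0\leq e_1/r$, we get
$$
\frac{3r}{r+2}(\mu-1)-24a_3\geq\frac{r^2+7r+4}{(r+1)(r+2)}\,e_*+\frac{(r-1)(r+10)}{2(r+2)}\,e_1 .
$$
Also $24a_2=\frac{6r+2}{r+1}e_*+3(r-1)e_1$. Put
$$
W=\frac{12}{r}\,\EE\Big[(r-\sigma_r)\big(\tfrac r2-\eta-\sigma_r\big)_+^2\Big].
$$
Compare the coefficients of $e_*\geq 0$ and of $e_1$ with those in Theorem \ref{estimate}. It suffices to choose $\theta$ and $c$ so that
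\begin{align}
(6r+2)\eta+4r(\theta-c)&\leq\frac{r^2+7r+4}{r+2},\label{condA}\\
3(r-1)\eta+6\theta^2+6c^2+W&\leq\frac{(r-1)(r+10)}{2(r+2)}.\label{condB}
\end{align}

\textit{Case $r=1$}---Take $\theta=c=0$. Both sides of \eqref{condA} are $4$, and both sides of \eqref{condB} are $0$.

\textit{Case $r=2$}---Take $\theta=\frac14$, $c=0$. Both sides of \eqref{condA} are $\frac{11}2$. We have
$$
W=6\int_0^{3/4}s(2-s)\big(\tfrac34-s\big)^2ds=\big(\tfrac34\big)^4-\tfrac15\big(\tfrac34\big)^5<0.27 .
$$
The left side of \eqref{condB} is $\frac98+W<1.4$, and the right side is $1.5$.

\textit{Case $r=3$}---Take $\theta=\frac25$, $c=0$. Both sides of \eqref{condA} are $\frac{34}5$. For $1\leq t\leq 2$ we have
$$
\EE(t-\sigma_3)_+^i=\frac{i!}{(i+3)!}\big(t^{i+3}-3(t-1)^{i+3}\big).
$$
With $t=1.4$ this gives
$$
W=4\Big(1.6\cdot\frac{1.4^5-3\cdot 0.4^5}{60}+\frac{1.4^6-3\cdot 0.4^6}{120}\Big)<0.83 .
$$
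The left side of \eqref{condB} is $1.56+W<2.4$, and the right side is $2.6$.

\textit{Case $r\geq 4$}---Take $\theta=\frac12$, $c=\frac14$. The left side of \eqref{condA} is $r$, so \eqref{condA} holds. The variable $T=\frac r2-\sigma_r$ is symmetric, with $\EE T^2=r/12$ and $\EE T^4\leq 3(r/12)^2$. By Cauchy--Schwarz, $\EE|T|^3\leq\sqrt3\,(r/12)^{3/2}$. Thus
$$
W=\frac{12}{r}\Big(\frac r2\,\EE T_+^2+\EE T_+^3\Big)\leq\frac r4+\frac{\sqrt r}{4}\leq\frac{3r}{8}.
$$
The left side of \eqref{condB} is at most $\frac{15+3r}{8}\leq\frac{r+3}{2}$. The right side is $\frac{r+7}{2}-\frac{12}{r+2}\geq\frac{r+3}{2}$.
\end{proof}

\section{Examples with homogeneous equations}

We check the estimate on the examples which led Kerner and N\'emethi to their constant \cite{KN2}. Suppose all the $f_i$ are homogeneous of degree $d\geq 2$. Then $\eb_i=d^r(d-1)^i$. The genus is the dimension of the part of the graded ring in degrees at most $rd-N$, so
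\begin{align*}
p_g&=\sum_{b\in\{0,\ldots,d-1\}^r}\binom{|b|}{3}\\
&=\frac{d^r}{24}\Big(\frac{r^2(r+1)}{2}(d-1)^3-r(2r+1)(d-1)^2+2r(d-1)\Big).
\end{align*}
This is exactly $a_3$, the main term of Theorem \ref{estimate}.

For fixed $r$ and $d\to\infty$ the ratio $\mu/p_g$ tends to $8(r+2)/r$. So the constant of Theorem \ref{main} cannot be increased in any codimension. For $d=2$ and $r\to\infty$ we have
$$
\frac{\mu}{C_{3,r}\,p_g}=1+\frac1r+O\Big(\frac1{r^2}\Big),
$$
so the inequality is also asymptotically sharp for intersections of quadrics.

\end{document}
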